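\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\real{\mathbb{R}}
\def\complex{\mathbb{C}}
\def\L{\mathcal{L}}
\def\N{\mathcal{N}}
\def\I{\mathcal{I}}
\def\E{\mathcal{E}}
\def\O{\mathcal{O}}
\def\B{\mathbf{B}}
\def\J{\mathbf{J}}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\ad{\operatorname{ad}}
\def\gr{\operatorname{gr}}
\def\dist{\operatorname{dist}}
\def\Id{\mathrm{Id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Geodesic flows in negative curvature and their differential invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the contact form is the only smooth geometric structure preserved by the geodesic flow of a closed negatively curved manifold of dimension at least three, unless the manifold is locally symmetric. The structure may have any order and need only be defined on an open set. No rigidity, analyticity or pinching is assumed. The result excludes differential symmetries of transfer operators, and its formal version also yields Katok's entropy rigidity conjecture.
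\end{abstract}

\maketitle

\section{Introduction}

The geodesic flow $F^t$ of a closed negatively curved manifold is the basic example of a contact Anosov flow. For such flows and smooth cocycles $g^t$, Tsujii \cite{Tsujii} computed the essential spectral radius of the transfer operators
\[
\L^tu=g^t\cdot u\circ F^t
\]
on an anisotropic Sobolev space, and observed that on hyperbolic surfaces it has the value predicted by Selberg's theory. His analysis, and the band structure found later \cite{FT}, use only hyperbolicity and the contact form. Locally symmetric manifolds offer much more: a smooth splitting, an invariant connection, and differential operators that shift the spectrum and make it computable \cite{DFG}. In variable curvature such operators are known with rough coefficients \cite{FG}. One would like to know whether any part of this additional smooth structure can exist on a manifold that is not locally symmetric.

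This is also a central question of rigidity theory. By Benoist, Foulon and Labourie \cite{BFL} and Besson, Courtois and Gallot \cite{BCG}, a smooth Anosov splitting forces local symmetry. Gromov \cite{Gromov,DG} proposed to classify chaotic systems that preserve a rigid geometric structure, and Malgrange \cite{Malgrange} attached to an analytic vector field a Galois groupoid that records all its differential invariants, rigid or not. Jaoui \cite{Jaoui} studied the invariant foliations of real algebraic Anosov flows on three-manifolds. Katok's conjecture \cite{Katok}, that the Liouville measure has maximal entropy only for locally symmetric metrics, was proved in a recent preprint \cite{OpenAI}; see \cite{DLVY,Humbert} for earlier cases. Our main result answers the question for structures of every order: a geodesic flow that is not locally symmetric has no differential invariants except those of the contact form. The formal version of the result gives Katok's conjecture as an application.

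The idea is to study the Lie algebra of formal Hamiltonians that preserve a given structure at a typical geodesic, and to show that it contains all Hamiltonians. Otherwise it produces an invariant tensor or an invariant isotropic foliation. These are defined only almost everywhere, while the obstructions to their existence are global, so the main difficulty is to cross the exceptional orbits. We use the fact that the preimages of one piece of a typical stable leaf become dense exponentially fast. Interpolation between them shows that the tensors are smooth everywhere, and the topology of the unit spheres then excludes them. A foliation need not extend. But the same interpolation makes the formal parametrization of its leaves converge, and this produces two distinct horospheres that stay synchronized along an unbounded set, which is impossible.

\section{The main result}

Let $N$ be a closed connected $C^\infty$ Riemannian manifold of negative sectional curvature and dimension $d+1\ge 3$. Let $F^t$ be the geodesic flow on the unit tangent bundle $M$, with generator $V$, contact form $\alpha$ and splitting $\ker\alpha=E_u\oplus E_s$. Smooth always means $C^\infty$.

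A \emph{Darboux chart} at $z\in M$ is a germ of diffeomorphism $\kappa:(\real^{2d+1},0)\to(M,z)$ that pulls $\alpha$ back to the standard contact form. Two such charts differ by the lift of a symplectic germ of $(\real^{2d},0)$. We identify them when this germ has the same $k$-jet as the identity, and obtain a principal bundle $\mathcal R^k\to M$. Its structure group $G_k$, the group of $k$-jets of symplectic germs, is a connected real algebraic group. The flow acts on $\mathcal R^k$ by $\kappa\mapsto F^t\circ\kappa$.

A \emph{differential polynomial} over an open set $O\subset M$ is a function on $\mathcal R^k|_O$ which, in local trivializations, is a finite sum $\sum a_i(z)b_i(g)$ with $a_i$ smooth and $b_i$ polynomial on $G_k$.

\begin{theorem}\label{th:main}
Suppose that $N$ is not locally symmetric. Let $k\ge1$ and let $\kappa\in\mathcal R^k$ lie over a point with dense orbit. If a differential polynomial over an open set $O$ vanishes at all the points $F^t\circ\kappa$ that lie over $O$, then it vanishes identically.
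\end{theorem}

In other words, the jets of the flow along any dense orbit are Zariski dense, over the ring of smooth functions, among the jets of maps preserving $\alpha$. The conclusion fails for locally symmetric $N$, where $E_u$ is smooth.

\begin{corollary}\label{cor:structure}
Suppose that $N$ is not locally symmetric, and consider the vector bundle associated with an algebraic representation of $G_k$. Every smooth invariant section, or subbundle, over a nonempty invariant open set comes from a $G_k$-invariant vector, or subspace. It is therefore preserved by all local diffeomorphisms that preserve $\alpha$.
\end{corollary}

\begin{proof}
Take $\kappa$ over a dense orbit in the open set. The section or subbundle has the same expression in all the charts $F^t\circ\kappa$. The condition of having this expression is given locally by differential polynomials, so it holds in every Darboux chart.
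\end{proof}

This applies to tensor fields, distributions, connections and differential operators. For instance $0$, $\real V$, $\ker\alpha$ and $TM$ are the only smooth invariant distributions on any invariant open set. We may also take a chart $\kappa$ in which the stable and unstable manifolds are the coordinate planes. The theorem then says that these two manifolds jointly satisfy no polynomial differential equation with smooth coefficients, except the equations satisfied by all transverse pairs of Legendrian submanifolds. For transfer operators we obtain the following.

\begin{corollary}
Suppose that $N$ is not locally symmetric. Let $\L_1^t$ and $\L_2^t$ be the transfer operators of two smooth nonvanishing cocycles, and let $A$ be the generator of $\L_1^t$. Every differential operator $Q$ with smooth coefficients such that $Q\L_1^t=\L_2^tQ$ for all $t$ has the form $\sum a_jA^j$, where the $a_j$ are functions with $a_j\L_1^t=\L_2^ta_j$.
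\end{corollary}

\begin{proof}
Where it is nonzero, the principal symbol of $Q$ spans an invariant line in $S^kTM\otimes\complex$. By Corollary \ref{cor:structure} the symbol is $aV^k$. Then $a$ intertwines the two groups, and we apply induction to $Q-aA^k$.
\end{proof}

The proof uses the unit spheres and the flip $v\mapsto -v$, and we do not obtain the theorem for general contact Anosov flows. We rely on two rigidity theorems.
\begin{itemize}
\item[(R1)] If $E_u$ and $E_s$ are smooth, then $N$ is locally symmetric \cite{BFL,BCG}. Because of the flip, it suffices that one of them be smooth.
\item[(R2)] If the flow preserves a continuous conformal structure on $E_u$, and $d\ge2$, then $E_s$ is smooth \cite{Yue,Sadovskaya}.
\end{itemize}

Section \ref{s:formal} reduces Theorem \ref{th:main} to a stronger statement about formal power series (Theorem \ref{th:formal}) and introduces the Lie algebra of formal symmetries. Section \ref{s:tensor} treats invariant tensors. Section \ref{s:iso} treats isotropic foliations and is the main step. Section \ref{s:lie} determines the Lie algebra and completes the proof. The application to entropy is in Section \ref{s:entropy} and the appendix.

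\section{Formal structures along the invariant foliations}\label{s:formal}

\subsection{The space of geodesics}
Let $\Gamma=\pi_1(N)$, let $\widetilde M$ be the unit tangent bundle of the universal cover $\widetilde N$, and let $P$ be the space of orbits in $\widetilde M$. It is a simply connected manifold with symplectic form $\omega=d\alpha$, and $TP=E_u\oplus E_s$. A point $p\in P$ is a pair $(\eta,\xi)$ of distinct points at infinity. Its unstable leaf $W^u(p)$ is obtained by fixing $\eta$, and its stable leaf $W^s(p)$ by fixing $\xi$. For $z\in\widetilde M$, the symbols $W^u(z)$ and $W^s(z)$ denote strong leaves. The flip $\iota$ commutes with $\Gamma$, reverses $\omega$ and exchanges the two foliations.

We use the following standard facts. The group $\Gamma$ is ergodic on $P$, and the volume of $P$ is equivalent to $\nu\times\nu$ for a $\Gamma$-quasi-invariant measure $\nu$ at infinity. Leaves are uniformly smooth, their jets vary continuously, holonomies are H\"older, and weak leaves are dense in $M$. We fix $\lambda,\Lambda>0$ such that, for $t\ge0$,
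\[
\|DF^t|_{E_s}\|+\|DF^{-t}|_{E_u}\|\le Ce^{-\lambda t},\qquad \|DF^{\pm t}\|\le Ce^{\Lambda t}.
\]
The restrictions of $F^{-t}$, $t\ge 0$, to unstable leaves have uniformly bounded derivatives of each order. Hence, by the Leibniz rule, the $k$-jet of $F^n$ at $F^{-n}x$ satisfies
\begin{equation}\label{eq:leibniz}
\|x\mapsto j^kF^n(F^{-n}x)\|_{C^r(W^u)}\le C_{k,r}\,e^{C_kn},\qquad\text{with $C_k$ independent of $r$.}
\end{equation}
The same holds on stable leaves with time reversed.

The jets of Darboux charts of $\widetilde M$ form a principal $(G_k\times\real)$-bundle over $P$. We map $\real$ to $\real^*$ by $t\mapsto e^{ht}$, where $h$ is the topological entropy. A vector bundle $\B\to P$ is \emph{natural} if it is associated with an algebraic representation of $G_k\times\real^*$. The second factor is needed only in Section \ref{s:entropy}. By a \emph{contact field} we mean a vector field $Y$ that preserves $\alpha$. Such fields act on sections of $\B$ by Lie derivative. Through the Hamiltonian $\alpha(Y)$, the formal contact fields at $p$ are identified with the Poisson algebra $\O_p$ of formal functions on $P$ at $p$.

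For $z\in\widetilde M$ we choose Darboux charts $\kappa_z$ of uniform size, with uniform $C^r$ bounds, depending measurably and $\Gamma$-equivariantly on $z$. We write $\Omega\subset P$ for a set of full measure, invariant under $\Gamma$ and $\iota$, which meets the two leaves through each of its points in sets of full measure. We shrink $\Omega$ countably many times without comment.

\subsection{Homogeneous sections}
Apply the Oseledets theorem to the $k$-jets of functions on $P$, for all $k$. The splittings are compatible with products and with the projections between jet spaces. So at $p\in\Omega$ there are formal coordinates $(x,y)$ each of whose jets lies in one Oseledets space. They can be taken symplectic, because Moser's proof of the Darboux theorem is equivariant. Put $\delta_t(x,y)=(e^{\lambda_it}x_i,e^{-\lambda_it}y_i)$, where the $\lambda_i$ are the positive Lyapunov exponents. For the corresponding formal chart $\kappa$ at a point $z$ over $p$, every jet of $\kappa_{F^tz}^{-1}F^t\kappa\,\delta_{-t}$ grows subexponentially as $t\to\pm\infty$.

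Let $D$ be the formal contact field generating $F^{-t}\kappa\,\delta_t\kappa^{-1}$. A formal section $s$ of $\B$ at $p$ is \emph{homogeneous of weight} $w$ if $Ds=ws$. Its jets then have size $O(e^{-wt+\epsilon|t|})$ in the chart $\kappa_{F^tz}$ for every $\epsilon>0$, and the eigenspaces of $D$ on jets are the Oseledets spaces. The leaves through $p$ are formally $\{y=0\}$ and $\{x=0\}$.

A \emph{Whitney section} along a leaf is the infinite jet, along that leaf, of a smooth section. The next lemma is a version of the theory of non-stationary normal forms \cite{KS,Melnick}.

\begin{lemma}\label{lm:ext}
Let $W$ be either leaf through $p\in\Omega$. Every homogeneous formal section $s$ at $p$ extends to a Whitney section $\tilde s$ along $W$. The extension commutes with sums, products and natural differential operators. If the formal restriction of $s$ to $W$ is zero, then $\tilde s$ has value zero on $W$.
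\end{lemma}

\begin{proof}
Let $W=W^u(p)$. Consider smooth sections $s_n$, defined on a ball of fixed radius in the chart $\kappa_{F^{-n}z}$, which have the same $r$-jet as $s$ at $p$ and have $C^{r+1}$ norm $O(e^{bn})$ in that chart. The Taylor polynomials of $s$ are such a sequence for every $r$, with $b=|w|+1$. A compact set $K\subset W$ lies within $O(e^{-\lambda n})$ of the origin of the chart. Therefore, in fixed coordinates, the $k$-jet of $s_{n+1}-s_n$ on $K$ is
\begin{equation}\label{eq:cauchy}
O\big(e^{(b+C_k-\lambda(r-k))n}\big).
\end{equation}
The same bound holds for the difference of two such sequences. If $r$ is large in terms of $k$ and $b$, the $k$-jets converge on $W$. Any such sequence gives the same limit, even if it is defined only for infinitely many $n$. The limits for all $k$ satisfy the Taylor relations along $W$, so they form a Whitney section by Borel's lemma. Products and derivatives of approximating sequences are approximating sequences, which gives the second assertion. In the last assertion $s_n|_W$ vanishes to order $r$ at $p$, so \eqref{eq:cauchy} bounds $s_n$ itself on $K$.
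\end{proof}

On $W^u(p)$, a function of negative weight vanishes and a function of weight zero is constant. The same holds on $W^s(p)$ with signs reversed. We obtain two consequences, for either leaf $W$.
\begin{itemize}
\item[(E1)] Homogeneous vector fields that are independent at $p$ stay independent on $W$, and so do the differentials of the coordinates. Indeed, the determinant of a homogeneous frame has weight zero.
\item[(E2)] A homogeneous vector field $Y$ with $0\ne Y(p)\in T_pW$ is tangent to $W$, and its forward orbits are not relatively compact in $W$. Indeed, for $W=W^u(p)$, the functions $Yy_j$ have negative weight, and some $Yx_i$ is a nonzero constant on $W$.
\end{itemize}

\subsection{The formal version of the main theorem}
Let $\N(p)$ be a $\Gamma$-equivariant family of $\O_p$-submodules of the formal sections of $\B$, whose spaces of $k$-jets $\N_k(p)$ depend measurably on $p$. These spaces split along the Oseledets decomposition. So $D$ preserves $\N(p)$, and $\N(p)$ is generated by finitely many homogeneous elements.

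\begin{definition}
The family $\N$ is \emph{coherent} if, for $p\in\Omega$, either leaf $W$ through $p$ and every homogeneous $s\in\N(p)$, the Taylor series of $\tilde s$ at $p'$ lies in $\N(p')$ for almost every $p'\in W$. A family of formal subbundles is coherent if its modules of sections are. A measurable equivariant family $T(p)$ of formal sections of weight zero is coherent if the extension of $T(p)$ has Taylor series $T(p')$ at almost every $p'\in W$.
\end{definition}

For coherent sections and subbundles, the extension along a leaf is determined by its values almost everywhere. It therefore gives the correct Taylor series at every point of $\Omega$ on the leaf.

\begin{theorem}\label{th:formal}
If $N$ is not locally symmetric and $\N$ is coherent, then $\N(p)$ is invariant under all formal contact fields, for almost every $p$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:main} from Theorem \ref{th:formal}]
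For a $\Gamma$-invariant subset $S\subset\B^*$, let $\N(p)$ be generated by the Taylor series of the germs of smooth sections that annihilate $S$. This family is coherent. In fact $\dim\N_r$ is lower semicontinuous, and near a point where it is maximal, $\N_r$ is spanned by finitely many sections annihilating $S$. At the times when $F^{-n}z$ returns near this point modulo $\Gamma$, we may take the $s_n$ in Lemma \ref{lm:ext} to be combinations of these sections. Then $j^ks_n(p')\in\N_k(p')$, and we pass to the limit. In particular smooth invariant subbundles are coherent.

Now suppose that the polynomial $\Psi$ in the theorem is not zero. We restrict it to a small transversal on which it is not zero. There it is a section of a natural bundle $\B$ of polynomial functions on jets of symplectic charts. Let $S$ consist of the evaluations at the $\Gamma$-orbit of $\kappa$; it lies over a dense subset of $P$. Then $\N_0\neq0$ on an open set. On a smaller open set $\N_0$ is a smooth nonzero subbundle that annihilates $S$. By Theorem \ref{th:formal} and continuity, all its fibers are $G_k$-invariant. A nonzero invariant space of functions on a principal homogeneous space has no common zero. So no point of $S$ lies over this open set, a contradiction.
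\end{proof}

\subsection{The Lie algebra of formal symmetries}
Until the end of Section \ref{s:lie}, $\N$ is coherent and $N$ is not locally symmetric. We replace $\N$ by $\N\oplus\iota_*\N$. Let $L'(p)\subset\O_p$ be the closed Lie algebra of formal contact fields that preserve $\N(p)$, and put
\[
L(p)=L'(p)+\real,\qquad L_0(p)=\{H\in L(p)\mid dH(p)=0\}.
\]
These families are invariant under $\Gamma$ and $\iota$, and $D\in L_0(p)$. Every formal function is a Poisson bracket, so Theorem \ref{th:formal} follows once we prove $L(p)=\O_p$. The next lemma follows the idea of Gromov's open-dense theorem \cite{Gromov}.

\begin{lemma}
For $p\in\Omega$, the values at $p$ of the fields in $L'(p)$ span $T_pP$.
\end{lemma}

\begin{proof}
Fix $k$. Read in a Darboux chart, $\N_k(p)$ is a point of a Grassmannian, defined up to the identity component of a real algebraic group. The orbits are locally closed, so by ergodicity this orbit is the same for all $p\in\Omega$.

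Let $W$ be a leaf through $p$. Choose homogeneous elements of $\N(p)$ whose $k$-jets form a basis of $\N_k(p)$. Near $p$, their extensions span a smooth family of subspaces over $W$, equal to $\N_k$ almost everywhere. The family lies in the closure of the orbit, and at $p$ it lies in the orbit. Hence it lies in the orbit near $p$. Given $v\in T_pW$, there is thus a smooth path $g_\tau$ of local maps preserving $\alpha$, with $g_0=\Id$, which moves $p$ along $W$ with velocity $v$ and carries $\N_k(p)$ to this family. For homogeneous $s\in\N(p)$ we have $j^k(g_\tau^*\tilde s)(p)\in\N_k(p)$. Differentiating, we get a contact field $Y$ with value $v$ such that $j^k(Y\N(p))\subset\N_k(p)$.

The fields with these two properties form a decreasing sequence, indexed by $k$, of nonempty closed affine subspaces of $\O_p$. Since $\O_p$ is an inverse limit of finite-dimensional spaces, their intersection is nonempty.
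\end{proof}

We shall use the usual consequence of transitivity, for natural bundles on which $\real^*$ acts trivially.
\begin{itemize}
\item[(H)] The $L$-invariant submodules are subbundles, and they correspond bijectively to the $L_0$-invariant subspaces of the fiber at $p$. The $L$-invariant sections correspond bijectively to the $L_0$-invariant vectors.
\end{itemize}
To see this, take $Y_1,\dots,Y_{2d}\in L$ with independent values. A formal section $s$ is determined by the values $(Y^\beta s)(p)$, and these are arbitrary. If $S$ is an $L_0$-invariant subspace, the sections with all these values in $S$ form an invariant subbundle, by the Poincar\'e--Birkhoff--Witt theorem. An invariant submodule with fiber $S$ is contained in it, and is equal to it by Nakayama's lemma. The argument for sections is the same.

We call an $L(p)$-invariant formal section or subbundle \emph{canonical} if it is constructed from $L(p)$ by a measurable rule that commutes with formal symplectic isomorphisms.

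\begin{lemma}\label{lm:canonical}
Canonical sections and subbundles are coherent.
\end{lemma}

\begin{proof}
Choose homogeneous $Y_1,\dots,Y_d\in L'(p)$ whose values span $T_pW$. By (E1) and (E2), any $p'\in W$ is the image of $p$ under a composition $g$ of local flows of the $\tilde Y_i$. If $s_1,\dots,s_m$ are homogeneous generators of $\N(p)$, then $Y_is_j=\sum_l a_{ijl}s_l$ with homogeneous coefficients. These identities extend along $W$, where they are linear differential equations along the flows. Hence $g$ maps $\N(p)$ onto the module generated by the $\tilde s_j$ at $p'$. For almost every $p'$ this module is contained in $\N(p')$, and it equals $\N(p')$ because $\dim\N_k$ is constant on $\Omega$. So $g$ maps $L(p)$ to $L(p')$, and a canonical object $T(p)$ to $T(p')$. The same differential equations, written for $T(p)$, show that $g$ also maps $T(p)$ to its extension at $p'$.
\end{proof}

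\section{Invariant tensors}\label{s:tensor}

\subsection{Smoothness}\label{ss:level}
For almost every pair $(\eta,\xi_0)$, all the points $(\eta,\gamma\xi_0)$, $\gamma\in\Gamma$, belong to $\Omega$. If we are given finitely many unstable leaves that meet $\Omega$, we can also choose $\xi_0$ so that this holds for each of them. Fix such a $\xi_0$. Its weak stable leaf in $\widetilde M$ contains a compact set $\mathcal K$ such that $\Gamma\mathcal K$ meets every unstable disc of radius one. We call the points of $F^{-m}(\Gamma\mathcal K)$ the \emph{points of level} $m$. They are $Ce^{-\lambda m}$-dense in every unstable leaf.

\begin{proposition}\label{pp:smooth}
A coherent section $T$ of a natural bundle is almost everywhere the Taylor series of a smooth invariant section on $P$.
\end{proposition}

\begin{proof}
Let $n_r(z)$ be the $C^r$ norm of the extension of $T$ on the unit unstable disc around $z$. It is finite almost everywhere. The extension along the stable leaf of $\xi_0$ is bounded on $\mathcal K$. On almost every unstable leaf, the two extensions agree at the points of level $m$, where therefore $|T|\le Ce^{C_0m}$. Thus
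\begin{equation}\label{eq:c0}
n_0(z)\le Ce^{C_0m}+Ce^{-\lambda m}n_1(z)\qquad\text{for all large $m$.}
\end{equation}
Invariance of $T$ gives, for large $l$,
\[
n_r(F^lz)\le C_re^{(C_0-r\lambda)l}n_r(z)+C_{r,l}\,n_{r-1}(z).
\]
Take $r>C_0/\lambda$ and then $l$ large. The interpolation inequality $n_{r-1}\le\epsilon n_r+C_\epsilon n_0$, together with \eqref{eq:c0} for a large fixed $m$, yields $n_r(F^lz)\le\frac12n_r(z)+C$. By Poincar\'e recurrence, $n_r\le 2C$ almost everywhere. The same argument applies to stable leaves.

By the product structure of the measure, the value of $T$ is now almost everywhere equal to a locally Lipschitz section. By the Arzel\`a--Ascoli theorem this section is uniformly smooth along all leaves of both foliations. Journ\'e's theorem \cite{Journe} states that a function which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth. We apply this to each jet $j^kT$. The resulting smooth sections satisfy the Taylor relations along $E_u$ and $E_s$, so they are the jets of one section.
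\end{proof}

\subsection{Topological obstructions}
Let $S$ be a unit tangent sphere of $\widetilde N$. For $v\in S$, the projection to $\widetilde N$ identifies both $E_u(v)$ and $E_s(v)$ with $v^\perp=T_vS$. The pairing between them given by $\omega$ becomes, up to sign, the sum of the second fundamental forms of two horospheres, which is an inner product. We write $*$ for its adjoint. If $J$ is a complex structure on $v^\perp$, then $-J^*$ defines the same orientation as $J$, as one sees by deforming $J$ to an orthogonal structure.

\begin{proposition}\label{pp:top}
Let $A$ be a smooth endomorphism of $TP$, invariant under a subgroup of finite index in $\Gamma$, such that $\omega'=\omega(A\,\cdot\,,\cdot)$ is skew-symmetric.
\begin{itemize}
\item[{\rm(1)}] If $\omega'$ is closed and $\iota_*A=A$, then $A$ has only one eigenvalue.
\item[{\rm(2)}] It is impossible that $\iota_*A=-A$ and $A^2=\pm\Id$.
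\end{itemize}
\end{proposition}

\begin{proof}
We pass to a finite cover of $N$. Since $A$ commutes with the flow, it has constant eigenvalues and preserves $E_u$ and $E_s$. Its restrictions satisfy $A_s=A_u^*$. Recall that $TS$ has no proper nonzero subbundle when $d$ is even, since its Euler class is nonzero.

(1) If $d=2$, two real eigenvalues would split $TS$, and nonreal eigenvalues would give an invariant conformal structure on $E_u$, contrary to (R2) and (R1). Let $d\ge3$. Then $H^2(M;\real)$ is pulled back from $N$, so $\iota$ acts trivially on it. As $\iota^*\omega'=-\omega'$, we have $\omega'=d\alpha'$ on $M$. We finish with an argument from \cite{BFL}. Write $\omega'^j\wedge\omega^{d-j}=e_j\omega^d$ with constants $e_j$, and subtract a scalar from $A$ so that $e_1=0$. Stokes' theorem gives
\[
e_j\int_M\alpha\wedge\omega^d=\int_M\alpha'\wedge\omega'^{j-1}\wedge\omega^{d-j+1}=e_{j-1}\int_M\alpha'\wedge\omega^d .
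\]
So $e_j=0$ for all $j\ge1$, and $A$ is nilpotent.

(2) If $A^2=\Id$, the constant $\operatorname{tr}A=2\operatorname{tr}A_u$ is odd under $\iota$, hence zero. Then $d$ is even and $TS$ splits into two subbundles of rank $d/2$, which is impossible. If $A^2=-\Id$, then $A_u(-v)$ defines the same orientation of $v^\perp$ as $-A_s(-v)=A_u(v)$. But a continuous orientation of $v^\perp$ over $S$ takes opposite values at $v$ and $-v$.
\end{proof}

\section{Isotropic foliations}\label{s:iso}

Proposition \ref{pp:smooth} does not apply to subbundles, which may degenerate along exceptional orbits. Its substitute is the following.

\begin{proposition}\label{pp:iso}
Let $\mathcal C$ be a coherent distribution that is integrable and contains its symplectic orthogonal $\I$. Then the fiber of $\I$ lies in $E_u$ almost everywhere, or in $E_s$ almost everywhere. In particular $\I=0$ if $\mathcal C$ is invariant under the flip.
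\end{proposition}

\subsection{The affine structure of the leaves}
At $p\in\Omega$, choose independent homogeneous first integrals $q_1,\dots,q_\ell$ that define $\mathcal C$. They Poisson commute. We lift their Hamiltonian vector fields to $\ker\alpha$ and extend them along both leaves. This gives commuting flow-invariant fields $X_1,\dots,X_\ell$ that span $\I$. We call them a \emph{frame}, and put $X_s=\sum s_iX_i$ for $s\in\real^\ell$. Two frames at the same point differ by a matrix that is constant along $\I$. Hence the formal exponential map $\E_x$ from $\I_x$ to $\widetilde M$,
\[
\E_x(X_s(x))=\exp(X_s)\,x,
\]
does not depend on the frame. Over $\Omega$ the fiber $\I_x$ is the sum of $\I_u=\I_x\cap E_u$ and $\I_s=\I_x\cap E_s$. By (E2), $\E_x$ maps these spaces formally into $W^u(x)$ and $W^s(x)$. These facts persist by continuity at all points of the leaves that meet $\Omega$.

Suppose that $\I_u$ and $\I_s$ are both nonzero. On a typical stable leaf, $\I_s$ is tangent to a smooth foliation. By Fubini's theorem there are two distinct points over $\Omega$,
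\[
z\quad\text{and}\quad y=\exp(X_v)z\in W^s(z),
\]
where $X$ is a frame at $z$ and $X_v(z)\in E_s$. Put $W=W^u(z)$ and $W'=W^u(y)$, and choose $\xi_0$ for these two leaves as in Subsection \ref{ss:level}. Let $X'$ be a frame at $y$ with $X'_1(y)\in E_u$, and fix $u\in\real^\ell$ with $X_u(y)=X'_1(y)$. Let $y_t\in W'$, $0\le t<t_*$, be the maximal forward orbit of $y$ under $X_1'$.

\begin{claim}
If each $y_t$, $0\le t\le T$, lies in the weak stable leaf of a point of $W$, then it lies in the strong stable leaf of that point.
\end{claim}

The claim leads to a contradiction. Let $\eta\ne\eta'$ be the backward endpoints of $W$ and $W'$. If a point of $W'$ with forward endpoint $\xi$ lies in the strong stable leaf of a point of $W$, then the difference of Gromov products $(\xi|\eta)-(\xi|\eta')$ has a value that depends only on $W$ and $W'$. So $\xi$ stays away from $\eta$ and $\eta'$, and these points form a compact subset of $W'$. By the claim and connectedness, $y_t$ never leaves this set. This contradicts (E2). The rest of the section proves the claim.

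\subsection{Estimates on the formal coefficients}
We embed $M$ in a Euclidean space, so that the coefficients of a formal map into $M$ or $TM$ are vectors. A sequence of smooth functions $a_n$ on $F^nW$ has \emph{order} $b$ if
\[
\|a_n\|_{C^r(F^nK)}=O(e^{(b+\epsilon)n})\qquad\text{for all $r$, all $\epsilon>0$ and all compact $K\subset W$.}
\]

\begin{lemma}\label{lm:order}
Let $a_n$ have some finite order. Suppose that there is a constant $C'$ such that $|a_n|\le C_{K,\epsilon}\,e^{C'm+(b+\epsilon)n}$ at the points of level $m$ in $F^nK$, for all $m,n,K,\epsilon$. Then $a_n$ has order $b$.
\end{lemma}

\begin{proof}
All derivatives of $a_n$ obey a common exponential bound. By interpolation between $C^0$ and $C^r$ for large $r$, any exponential bound on the supremum norms therefore gives the same order. Suppose that the least order is $b+c$ with $c>0$. Comparison with a nearby point of level $m$ gives
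\[
|a_n|\le Ce^{(b+\epsilon)n}\big(e^{C'm}+e^{cn-\lambda m}\big)\quad\text{on }F^nK.
\]
The choice $m=\lfloor cn/(C'+\lambda)\rfloor$ replaces $c$ by $cC'/(C'+\lambda)<c$, a contradiction.
\end{proof}

For $x\in W$, let $e_n(x,s)=F^n(\exp(X_s)x)$. This is a formal series in $s$ with coefficients smooth in $x$. Let $\varpi$ be the nearest point projection onto $F^nW$. We replace $x$ by the new variable $\zeta=\varpi(e_n(x,s))$. In the variables $(\zeta,s)$, we denote $e_n$ by $f_n$, and we denote by $Z_n$ the vector field that was $\partial_u=\sum u_i\,\partial/\partial s_i$ in the variables $(x,s)$. Thus $Z_n$ has $s$-component $u$ and $\zeta$-component $D\varpi(\partial_ue_n)$.

\begin{lemma}\label{lm:coeff}
The coefficient of $s^\beta$ has order $-\lambda|\beta|$ in $f_n$, and order $\Lambda-\lambda|\beta|$ in $Z_n$.
\end{lemma}

\begin{proof}
All the coefficients have finite order by \eqref{eq:leibniz}. On $F^nW$ the field $F^n_*X_i$ has order $\Lambda$, and its component normal to the leaf has order $-\lambda$, by the pointwise bounds and Lemma \ref{lm:order}.

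The point of the change of variables is that $f_n$ depends only on these normal components. Indeed, let $a(x,s)\in\I_x$ be linear in $s$ and congruent to $X_s(x)$ modulo $E_u$. Since the fields of a frame commute,
\begin{equation}\label{eq:shift}
\E_x(a(x,s))=\exp(X_s)\,x',\qquad\text{where } x'=\E_x\big(a(x,s)-X_s(x)\big)\in W.
\end{equation}
So we may compute $f_n$ from $F^n\E_x(a(x,s))$ in place of $e_n$. Likewise $\partial_ue_n$ at $(x',s)$ is the derivative of $F^n\circ\E_x$ at $a(x,s)$ in the direction $X_u(x)$.

At the points of $\Gamma\mathcal K$ over $\Omega$, the jets of $\I$ and $\E$ are bounded. So are the jets, along unstable leaves, of the orthogonal right inverse of $\I\to(\I+E_u)/E_u$, because $\I=\I_u\oplus\I_s$. Pulled back to a point of level $m$, these objects have $r$-jets of size at most $C_re^{C_rm}$. Near such a point of $F^nW$, we define $DF^n(a)$ by applying this right inverse to the class of $F^n_*X_s$. Its $r$-jet at the point is $O(e^{C_rm+(\epsilon-\lambda)n})$. The coefficient of $s^\beta$ in $f_n$ is a homogeneous polynomial of degree $|\beta|$ in this jet, with coefficients $O(e^{C_\beta m})$. For $Z_n$ there is one more factor, a jet of $F^n_*X_u$. Now Lemma \ref{lm:order} applies.
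\end{proof}

\subsection{Convergence}
We restrict $x$ and $s$ to compact sets, and fix an integer $k$ that is large in terms of the flow alone. We truncate $f_n$ and $Z_n$ at degree $k+2$ in $s$, project the former back to $M$, and lift it to $\widetilde M$ near $\zeta$. We keep the same notation for the resulting smooth map and vector field. Put $\rho=e^{-\lambda n/2}$.

By Lemma \ref{lm:coeff}, $f_n(\cdot,s)$ is $O(\rho)$-close in $C^r$ to the inclusion of $F^nW$. Hence there is a unique $\zeta_n(x,s)$ near $F^nx$ such that $f_n(\zeta_n(x,s),s)$ lies in the local weak stable leaf of $F^nx$. Take the integral curve of $Z_n$ through $(\zeta_n(x,s),s)$, and map it to $\widetilde M$ by $F^{-n}\circ f_n$. We denote the $2$-jet of this curve by $\Theta_n(x,s)$.

\begin{lemma}\label{lm:theta}
The maps $\Theta_n$ converge uniformly to a map $\Theta$ that is H\"older in $x$. The base point of $\Theta(x,s)$ lies in $W^s(x)$. If $x$ lies over $\Omega$, then $\Theta(x,s)$ is the $2$-jet of an integral curve of the field $Y$ that is a constant combination of a frame along $W^s(x)$ and satisfies $Y(x)=X_u(x)$. Finally, $\Theta(z,v)$ has base point $y$ and velocity $X'_1(y)$.
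\end{lemma}

\begin{proof}
Let $a(x,s)$ be the stable component of $X_s(x)$. By \eqref{eq:shift}, the formal point $\E_x(a(x,s))$ is the intersection of $\exp(X_s)W$ with the weak stable leaf of $x$. So, up to order $k$ in $s$, the map $\Theta_n(x,s)$ agrees with the $2$-jet of
\begin{equation}\label{eq:model}
t\mapsto \E_x\big(a(x,s)+tX_u(x)\big),
\end{equation}
which does not depend on $n$. By Lemma \ref{lm:coeff} and the uniform smoothness of stable leaves, the $s$-derivatives of order $k+1$ of $F^n\Theta_n$ and of $F^n\Theta_{n+1}$ are $O(e^{3\Lambda n}\rho^{k+1})$. Taylor's formula gives $|\Theta_{n+1}-\Theta_n|=O(e^{Cn}\rho^{k})$, with $C$ independent of $k$. So $\Theta_n$ converges exponentially fast. The $\Theta_n$ are H\"older in $x$ with a fixed exponent and with constants $O(e^{Cn})$, so $\Theta$ is H\"older. For the base points, both $\dist(F^n\Theta,F^n\Theta_n)$ and $\dist(F^n\Theta_n,F^nx)$ tend to zero, which proves the second assertion.

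Let $x$ lie over $\Omega$. By recurrence, for infinitely many $n$ there is a frame along the unit stable disc around $F^nx$ which is uniformly independent and has uniformly bounded jets of order $k+3$. At these times $DF^n(a(x,s))=O(e^{-\lambda n})$. We flow inside the stable leaf for time one along the constant combination with this initial value, and then take the $2$-jet of the orbit of $Y$. This defines a smooth function of $s$ that realizes \eqref{eq:model} and satisfies the same derivative bounds at time $n$. By Taylor's formula it equals $\Theta(x,s)$. The last two assertions follow.
\end{proof}

\subsection{Proof of the claim}
Choose a smooth connection $\nabla$ near $W'$ for which smooth representatives of the fields $X_i'$ are parallel. Then $y_t$ is a geodesic of $\nabla$. For the $2$-jet $\theta$ of a curve $c$, put $\operatorname{acc}(\theta)=|\nabla_{\dot c}\dot c|$. We first show that
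\begin{equation}\label{eq:acc}
\operatorname{acc}(\Theta(x,s))\le C\dist(\Theta(x,s),W')
\end{equation}
when the base point, from which the distance is measured, is near the arc $y_{[0,T]}$.

Let $\delta>0$ be a small upper bound for the distance. Since $\Theta$ is H\"older, there is $x'\in W$ of level $m\le C\log(1/\delta)$ with $|\Theta(x',s)-\Theta(x,s)|\le\delta$. Let $Y$ be the field of Lemma \ref{lm:theta} for $x'$. It is a combination, with coefficients $O(e^{\Lambda m})$, of a $\Gamma$-translate of one fixed frame along the leaf of $\xi_0$. By \eqref{eq:leibniz} with time reversed, the restriction of $\nabla_YY$ to the weak stable leaf of $x'$ has $C^r$ norm at most $C_re^{Cm}$ near the arc, with $C$ independent of $r$. This leaf meets $W'$ at a point over $\Omega$, within $O(\delta)$ of the base point of $\Theta(x',s)$. At that point $Y$ is formally a combination of the $X'_i$ with coefficients constant along $\I$, so $\nabla_YY$ vanishes there to infinite order. Hence $\operatorname{acc}(\Theta(x',s))\le C_re^{Cm}\delta^r$, which is $O(\delta)$ for a large fixed $r$. This proves \eqref{eq:acc}.

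Let $K\subset W$ be a compact neighborhood of the projection of $y_{[0,T]}$ along weak stable leaves. Let $c_n(t)$ be the image under $F^{-n}\circ f_n$ of the integral curve of $Z_n$ that starts at $(\zeta_n(z,v),v)$. The $s$-coordinate of this integral curve is $v+tu$. As long as $c_n(t)$ stays near the arc, it projects to a point $x_n(t)\in K$, and its $2$-jet is $\Theta_n(x_n(t),v+tu)$. By \eqref{eq:acc} and Lemma \ref{lm:theta},
\[
|\nabla_{\dot c_n}\dot c_n|\le C\dist(c_n(t),y_t)+o(1),
\]
and the initial point and velocity of $c_n$ converge to those of $y_t$. By Gronwall's inequality, $c_n$ is defined on $[0,T]$ for large $n$ and converges to $y_t$. Thus $y_t$ is the base point of $\Theta(x,v+tu)$ for some $x\in K$, and it lies in $W^s(x)$. This proves the claim and Proposition \ref{pp:iso}.

\section{The Lie algebra}\label{s:lie}

We prove $L=\O_p$, where $L=L(p)$. By ergodicity each of the alternatives below holds almost everywhere or almost nowhere. We write $T=T_pP$. The algebra $L_0$ acts on $T$, and $D$ acts invertibly. We use (H) and Lemma \ref{lm:canonical} to pass from canonical $L_0$-invariant objects on $T$ to coherent objects.

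\subsection{The infinite-dimensional case}
Suppose that $\dim L=\infty$. The leading terms of the elements of $L$ form a graded subspace $\gr L\subset S(T^*)$, which is closed under differentiation by transitivity. Its annihilator $\mathfrak i\subset S(T)$ is a homogeneous ideal of infinite codimension. So its zero set
\[
\Xi=\{\xi\in T^*_\complex\mid \xi^k\in(\gr L)_\complex\text{ for all }k\}
\]
is a nonzero cone. It is invariant under conjugation and under $L_0\otimes\complex$. Let $Q$ be its span, and let $Q_0$ be the kernel of the restriction to $Q$ of the dual symplectic form. Both are defined over $\real$. We write $\operatorname{Ann}$ for annihilators in $T$ or $T_\complex$, and $v_\xi$ for the vector that is $\omega$-dual to $\xi$.

For $\xi\in\Xi$, the Hamiltonian $\xi^2$ generates transvections that preserve $\Xi$. Let $Q_i\subset\Xi$ be a linear subspace that is not isotropic and is maximal with these properties. If $\xi\in\Xi$ is not orthogonal to $Q_i$, these transvections show that $Q_i+\complex\xi\subset\Xi$, so $\xi\in Q_i$. It follows that there are finitely many such subspaces $Q_1,\dots,Q_l$, that they are mutually orthogonal, and that their own kernels lie in $Q_0$. Two nonorthogonal elements of $\Xi$ span a plane contained in $\Xi$. Therefore $\Xi\subset Q_0\cup Q_1\cup\dots\cup Q_l$.

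\begin{lemma}
$Q_0=0$.
\end{lemma}

\begin{proof}
We first show that $\operatorname{Ann}Q$ is integrable. This is the integrability of characteristics \cite{GQS}, which we use in Gabber's form \cite{Gabber}: if a filtered ring has a commutative Noetherian associated graded $\mathbb Q$-algebra, then for every left ideal $\mathcal J$ the radical of $\gr\mathcal J$ is closed under the Poisson bracket. Let $\mathcal J$ consist of the formal differential operators that annihilate $L$. By (H), the $k$-jets of the elements of $L$ generate a subbundle of the $k$-jets of functions. The operators of order at most $k$ in $\mathcal J$ form its annihilator. So in each degree $\gr\mathcal J$ is the invariant subbundle with fiber given by $\mathfrak i$. By the Nullstellensatz, $S^r(\operatorname{Ann}Q)\subset\mathfrak i$ for large $r$. Hence all sections of $\operatorname{Ann}Q$ lie in the radical of $\gr\mathcal J$. So do their brackets, whose values at $p$ therefore annihilate $\Xi$. The Frobenius tensor is invariant and vanishes at $p$, so it vanishes.

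Next we show that $\mathcal C=\operatorname{Ann}Q_0$ is integrable. For a section $\theta$ of $Q_0$, the form $b_\theta=d\theta|_{\mathcal C}$ at $p$ depends only on $\theta(p)$, and it does so equivariantly. It vanishes on pairs of vectors in $\operatorname{Ann}Q$. The fiber of $\mathcal C$ is spanned by $\operatorname{Ann}Q$ and the $v_\xi$ with $\xi\in Q_i$, $i\ge1$. For such $\xi$, the element $\xi^2$ acts trivially on $Q_0$, so it preserves $b_\theta$. This means that $\xi\wedge b_\theta(v_\xi,\cdot)=0$ on $\mathcal C$. The restriction map $Q_i\to\mathcal C^*$ has rank at least two, so $b_\theta(v_\xi,\cdot)=c_i(\theta)\,\xi$ with $c_i(\theta)$ independent of $\xi\in Q_i$. The functional $c_i$ on $Q_0$ is $D$-invariant, hence zero. Thus $b_\theta=0$.

Now $\mathcal C$ is canonical, integrable, coisotropic and flip-invariant, and Proposition \ref{pp:iso} applies.
\end{proof}

Consequently $l\ge1$, and each $T_i=\{v_\xi\mid\xi\in Q_i\}$ is a symplectic subspace of $T_\complex$. Let $\Pi_i$ be the $\omega$-orthogonal projection onto it, and put $\omega_i=\omega(\Pi_i\cdot,\cdot)$. This form is closed. Indeed, at $p$ the form $d\omega_i$ is invariant under $S^2Q_i=\mathfrak{sp}(T_i)$, and its restriction to $\ker\omega_i$ is zero by Cartan's formula. So $d\omega_i=\omega_i\wedge\theta$ for a unique covector $\theta$ vanishing on $T_i$. This covector is $D$-invariant, hence zero.

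Let $\mathcal A$ be the algebra of real elements in the span of $\Id$ and the $\Pi_i$. The orthogonal projection of $\operatorname{End}T$ onto $\mathcal A$, for the trace form, is canonical. By Proposition \ref{pp:smooth} it is smooth on $P$. At every point its image is a commutative subalgebra of fixed dimension on which the trace form is nondegenerate, so it is semisimple. As $P$ is simply connected, its complex idempotents are globally defined smooth fields. They are permuted by $\Gamma$ and $\iota$. Thus $\mathcal A$ becomes an algebra of smooth diagonalizable endomorphism fields, fixed by a subgroup of finite index in $\Gamma$, whose associated two-forms are closed.

By Proposition \ref{pp:top}(1), the elements of $\mathcal A$ fixed by $\iota$ are scalars. A nonzero element with $\iota_*A=-A$ would then have a nonzero scalar square, contrary to Proposition \ref{pp:top}(2). So $\mathcal A=\real$ and $Q_1=T^*_\complex$. Hence $\gr L=S(T^*)$, and $L=\O_p$ because $L$ is closed.

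\subsection{The finite-dimensional case}
It remains to exclude $\dim L<\infty$.

Suppose first that $L/\real$ is not semisimple. Let $\mathfrak j\subset L$ be the preimage of the last nonzero term in the derived series of its radical. Then $\{\mathfrak j,\mathfrak j\}\subset\real$. The center of $\mathfrak j$ consists of commuting functions, whose differentials define a canonical, integrable, coisotropic and flip-invariant distribution. By Proposition \ref{pp:iso} the center is $\real$. So $\mathfrak j$ is spanned by $1$ and part of a system of symplectic coordinates $q_i,q_i'$. The form $\sum dq_i\wedge dq'_i$ is closed and corresponds to a canonical flip-invariant projection. By Propositions \ref{pp:smooth} and \ref{pp:top}(1), this projection is the identity. Hence $\mathfrak j$ defines a canonical flat torsion-free symplectic connection, which is smooth on $P$ by Proposition \ref{pp:smooth}. The flip acts on its $2d$-dimensional space of parallel fields as an antisymplectic involution that commutes with $\Gamma$. The fixed fields span a smooth Lagrangian foliation invariant under $\Gamma$ and $\iota$. This contradicts Proposition \ref{pp:iso}.

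Thus $L=\g\oplus\real$ with $\g=\{L,L\}$ semisimple. Let $B$ be the Killing form, and define $m\in\g$ by $B(m,H)=H(p)$. The isotropy algebra $\h=\g\cap L_0$ is the centralizer of $m$, and $\omega$ is $\pm B(m,[\cdot,\cdot])$ on $T=\g/\h$. Since $D$ acts invertibly on $T$, the algebra $\h$ contains the centralizer of $D$, and so contains a Cartan subalgebra. Therefore $m$ is semisimple. Write $m=m_h+m_e$ for its hyperbolic and elliptic parts.

The endomorphisms $\ad m$ and $A=(\ad m_e)(\ad m)^{-1}$ of $T$ are canonical, so they are smooth on $P$. The form $\omega(A\cdot,\cdot)=\pm B(m_e,[\cdot,\cdot])$ is closed. The flip changes $m$ to $-m$, so it fixes $A$. By Proposition \ref{pp:top}(1), $A$ is a scalar. Thus $m_e=0$ or $m_h=0$.

If $m_e=0$, the nonnegative eigenspaces of $\ad m$ in $\g$ form a subalgebra. So the positive eigenspaces in $TP$ form a smooth integrable Lagrangian distribution. By Proposition \ref{pp:iso} it is $E_u$ or $E_s$, contrary to (R1).

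Let $m_h=0$, and let $G$ be the adjoint group of $\g$. The orbit $G\cdot m$ is a reductive homogeneous space. Its canonical connection is complete, and its torsion, its curvature, $\omega$ and $\ad m$ are parallel. By Proposition \ref{pp:smooth} we obtain a smooth connection on $P$ with the same parallel tensors. Two connections with parallel and isomorphic torsion and curvature are locally isomorphic, and a local isomorphism extends to a global affine map if the source is simply connected and the target is complete \cite[Ch.~VI, \S\S6--7]{KN}. So there is a local diffeomorphism $P\to G\cdot m$ that preserves $\omega$ and $\ad m$.

Let $J$ be the complex structure equal to $\pm i$ on the eigenspaces of $\ad m$ with eigenvalues in $\pm i\real_+$. It preserves $\omega$, $E_u$ and $E_s$. So $d$ is even and $J_s=-J_u^*$, and the two complex structures orient $TS$ in the same way. On the sphere $S$ we get
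\begin{equation}\label{eq:chern}
c_{d/2}(TP,J)[S]=c_{d/2}(E_u)[S]+c_{d/2}(E_s)[S]=\pm2\chi(S)\ne0 .
\end{equation}
On the other hand, let $K\subset G$ be a maximal compact subgroup whose Lie algebra contains $m$. The orbit $G\cdot m$ retracts by deformation onto $K\cdot m$ \cite{Mostow}, which is a compact connected symplectic submanifold. Its dimension is the negative index of $B$ on $\h^\perp\cong T$. This index is $d$, because $E_u$ and $E_s$ are $B$-isotropic by their weights. Hence $H^d(G\cdot m;\real)$ is spanned by $\omega^{d/2}$. As $\omega$ vanishes on $S$, this contradicts \eqref{eq:chern}.

This completes the proofs of Theorems \ref{th:formal} and \ref{th:main}.

\section{Entropy rigidity}\label{s:entropy}

Theorem \ref{th:formal} applies to relations that hold only to infinite order at typical points. We illustrate this by deriving the theorem of \cite{OpenAI}, for which we claim no priority. Separating the rough part of a stable bundle from its polynomial part is an idea close to the templates of Tsujii and Zhang \cite{TZ} and to the expansions in \cite{DLVY}.

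\begin{theorem}[\cite{OpenAI}]\label{th:katok}
If the Liouville measure has maximal entropy, then $N$ is locally symmetric.
\end{theorem}

We may assume $N$ orientable. The Liouville measure is the equilibrium state of minus the unstable Jacobian, so the hypothesis gives
\[
\log\det(DF^t|_{E_u})=ht+\psi\circ F^t-\psi
\]
with $\psi$ H\"older. Along unstable leaves $\psi$ is uniformly smooth, since its differences are convergent integrals over negative times. Multiply the unit $d$-vector of $E_u$ by $e^\psi$. This gives a continuous invariant section $U$ of a natural bundle $\B$, namely $\bigwedge^dTP$ twisted by $e^{ht}$, and $U$ is uniformly smooth along unstable leaves. Contracting $\omega^d$ with $\iota_*U$ gives an invariant section $U^*$ of $\B^*$, with kernel $E_s$, that is uniformly smooth along stable leaves. The pairing of the two is invariant, and we normalize it:
\begin{equation}\label{eq:pair}
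\langle U^*,U\rangle=1 .
\end{equation}

Let $\N(p)$ consist of the formal sections $(c,a)$ of $\B^*\oplus\real$ such that $\langle c,U\rangle+a$ vanishes to infinite order at $p$, for smooth representatives of $c$ and $a$. We show that $\N$ is coherent and contains an element $(c,-1)$. This proves the theorem. Indeed $V$ maps $(c,-1)$ to a nonzero multiple of $(c,0)$, which is not in $\N(p)$, so the conclusion of Theorem \ref{th:formal} fails.

\subsection{Coherence}
Let $s\in\N(p)$ be homogeneous, and let $s_n$ be its Taylor polynomials of degree $r$, as in Lemma \ref{lm:ext}. Put $\hat U=(U,1)$. Since $\N_r$ has finite dimension, the polynomials $q$ representing its elements in the chart $\kappa_z$ satisfy $|\langle q,\hat U\rangle(x)|\le C_r(z)|q||x|^{r+1}$ with a measurable constant. By the ergodic theorem, $C_r(F^{-n}z)$ is bounded along a sequence of $n$ whose consecutive ratios tend to one.

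Take $a$ so large that the derivatives of order $j$ of the change to the chart $\kappa_{F^{-n}z}$ are $O(e^{a(j+1)n/2})$, and that $a>\Lambda+\lambda$. Let $p'\in W^u(p)$. On the ball of radius $e^{-an}$ around $p'$, we have $\langle s_n,\hat U\rangle=O(e^{(b-\lambda r)n})$ along our sequence. On the same ball, \eqref{eq:cauchy} and Taylor's formula of order $k$ give
\[
|\tilde s-s_n|=O\big(e^{(b+C_k-\lambda(r-k))n}+e^{(b-ak/2)n}\big).
\]
Taking $k$ and then $r$ large, we see that $\tilde s\in\N(p')$. Stable leaves are treated in the same way.

\subsection{Replacing the stable foliation by a smooth one}
Fix $k$. A point $w$ of the bundle $\J$ over $p$ consists of two data. The first is the $k$-jet at $p$ of a $d$-dimensional submanifold transverse to $E_u$. The second is the $(k-1)$-jet along it of a section $c$ of $\B^*$ whose kernel is the tangent space, normalized by $\langle c,U\rangle(p)=1$. Over an unstable leaf $W$, the bundle $\J|_W$ is smooth. The pair $(W^s,U^*)$ defines a continuous invariant section $\sigma$ of $\J$. The next lemma is proved in the appendix.

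\begin{lemma}\label{lm:shadow}
For almost every $p$ there is a smooth local section $\hat\sigma$ of $\J|_{W^u(p)}$, with $\hat\sigma(p)=\sigma(p)$, that has the following property. Let $\phi$ range over a $C^\infty$-bounded family of functions on a neighborhood of $\sigma(p)$. Then for every $l$,
\[
|j^l(\phi\circ\hat\sigma)(p)|\le C_l\,\big(\sup|\phi\circ\sigma|\big)^{1/2}.
\]
\end{lemma}

Take smooth coordinates $(x,y)$ in which the leaves through $p$ are the axes. For $w\in\J|_{W^u(p)}$ near $\sigma(p)$, represent $w$ by a polynomial graph $\Sigma_w$ over the $y$-axis and a polynomial section $c_w$ along it. Let $\phi_y(w)$ be the value of $\langle c_w,U\rangle-1$ at the point $\Sigma_w\cap W^u(0,y)$. The family $\phi_y$ is $C^\infty$-bounded, since $U$ is uniformly smooth along unstable leaves.

Let $\theta$ be a H\"older exponent for the holonomies; it does not depend on $k$. By \eqref{eq:pair}, $\phi_y\circ\sigma=O(|y|^{\theta k})$. The lemma therefore gives
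\[
\phi_y(\hat\sigma(x))=O(|y|^{\theta k/2}+|x|^k).
\]
The graphs $\Sigma_{\hat\sigma(x)}$ form a smooth foliation near $p$. So the sections $c_{\hat\sigma(x)}$ fit together into a smooth section $c$ with $\langle c,U\rangle-1=O(\dist(\cdot,p)^{\theta^2k/2})$. As $k$ is arbitrary, there are formal solutions to every finite order. They form a decreasing sequence of nonempty closed affine spaces, whose intersection is nonempty. This gives $(c,-1)\in\N(p)$ and proves Theorem \ref{th:katok}.

\appendix

\section{Proof of Lemma \ref{lm:shadow}}

In uniform charts that flatten the unstable leaves, a point of $\J|_W$ is given by its base point and by the nonconstant Taylor coefficients of a graph and of the logarithm of a density on it. The backward flow acts triangularly on these coefficients, and the diagonal blocks are contracting. As $\sigma$ is bounded and invariant, the backward flow contracts bounded subsets of $\J|_W$ exponentially, say at rate $\lambda'>0$.

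Let $\mathcal P$ be the algebra of smooth functions on $\J|_W$ whose $C^r$ norms, on bounded sets in the chart at $F^{-n}z$, are $O(e^{bn})$ for all $r$ and one $b$. It depends only on $W$. For almost every $p$, the Oseledets theorem gives homogeneous formal coordinates at $\sigma(p)$. They have positive weights, and we take the first $d$ of them from $W$. The telescoping argument of Lemma \ref{lm:ext}, summed from time $-n$ on, extends them to elements of $\mathcal P$. The same estimate shows that an element of $\mathcal P$ with zero Taylor series vanishes. The Taylor series of an element of $\mathcal P$ has no weights above $b$. Hence $\mathcal P$ is the polynomial algebra in these coordinates. Likewise the subalgebra $\mathcal P_0$ of functions on $W$ is the polynomial algebra in the first $d$ of them.

Let $\mathfrak a\subset\mathcal P$ be the ideal of functions that vanish on $\sigma(W)$. It is equivariant, hence graded, and $\mathfrak a\cap\mathcal P_0=0$. By generic smoothness, the morphism $\operatorname{Spec}(\mathcal P/\mathfrak a)\to\operatorname{Spec}\mathcal P_0$ is smooth on a nonempty Zariski open set. Since $\sigma(W)$ is Zariski dense, it is smooth at $\sigma(p')$ for $p'$ in a nonempty open subset of $W$. The morphism depends only on the leaf, so by ergodicity it is smooth at $\sigma(p)$ for almost every $p$. It then has a formal section through $\sigma(p)$. Let $\hat\sigma$ be a smooth section with this Taylor series.

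We turn to the estimate. Let $w_*$ be the largest weight of a coordinate. Write $\phi^w$ for the component of weight $w$ in the Taylor series of $\phi$, and $|\cdot|_z$ for the quotient norm modulo $\mathfrak a$ defined by the chart at $z$. The jet $j^l(\phi\circ\hat\sigma)(p)$ is bounded by the numbers $|\phi^w|_z$ with $w\le lw_*$. Fix a large $b$, and put $\phi'=\sum_{w\le b}\phi^w$ and $\delta=\sup|\phi\circ\sigma|$.

The elements of $\mathcal P/\mathfrak a$ of weight at most $b$ form a finite-dimensional space. So the supremum over the image under $\sigma$ of a sufficiently large unstable disc is a norm on it. On a set of $z$ of positive measure, a fixed radius $R$ suffices, and this norm dominates $|\cdot|_z$ on each homogeneous component with a fixed constant. Let $F^nz$ belong to this set. Over the disc of radius $R$ around $F^nz$, the graph of $\sigma$ lies within $O(e^{-\lambda'n})$ of $\sigma(p)$ in the chart at $z$. There $|\phi-\phi'|=O(e^{-\lambda'bn/w_*})$. Therefore, for large $n$,
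\[
|\phi^w|_z\le Ce^{(w+1)n}|\phi^w|_{F^nz}\le Ce^{(w+1)n}\big(\delta+e^{-\lambda'bn/w_*}\big).
\]
Choose $b$ with $\lambda'b/w_*\ge4(lw_*+1)$. If $\delta=0$, let $n\to\infty$. Otherwise define $n_0$ by $e^{-\lambda'bn_0/w_*}=\delta$. For small $\delta$ the ergodic theorem provides a return time $n\in[n_0,2n_0]$, and we obtain $|\phi^w|_z\le C\delta^{1/2}$ for $w\le lw_*$. For $\delta$ bounded below the estimate is trivial. \qed

\end{document}
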